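# Solitary water waves from every symmetric KP-I lump

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every lump of the stationary KP-I equation is nondegenerate, and that there is exactly one symmetric lump of each degree $k(k+1)$. For every Bond number $\sigma>1/3$ and every $k\ge1$ we then construct a family of fully localised three-dimensional gravity–capillary solitary waves modelled on the $k$-th lump. We prove an optimal error estimate and local uniqueness. In particular, the number of geometrically distinct solitary waves of a given speed tends to infinity as the speed increases to its critical value.

## 1. Introduction

### 1.1 The problem

Normalise gravity and depth to $1$, fix $\sigma>1/3$, and write $\nabla=(\partial_{x_1},\partial_{x_2})$. A wave of speed $c$ solves

$$
\begin{aligned}
&\nabla\!\cdot\!\nabla\Phi+\Phi_{x_3x_3}=0 &&(-1<x_3<\eta),\\
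&\Phi_{x_3}=0&&(x_3=-1),\\
&\Phi_{x_3}-\nabla\eta\cdot\nabla\Phi=-c\eta_{x_1}&&(x_3=\eta),\\
&-c\Phi_{x_1}+\tfrac12(|\nabla\Phi|^2+\Phi_{x_3}^2)+\eta=\sigma\nabla\!\cdot\!\frac{\nabla\eta}{\sqrt{1+|\nabla\eta|^2}}&&(x_3=\eta).
\end{aligned}\tag{1.1}
$$

A *solitary wave* is a classical solution with $0\ne\eta\in H^6(\mathbb R^2)$, $\inf\eta>-1$ and finite kinetic energy. Potentials differing by a constant are identified. Put $\xi=\Phi|_{x_3=\eta}$ and

$$c=(1+\varepsilon^2)^{-1/2},\qquad X=(x,y)=(\varepsilon x_1,\varepsilon^2x_2),\qquad \eta=\varepsilon^2h(X),\qquad \xi=\varepsilon f(X).$$

With $\beta=\sigma-\frac13$ and $\Delta=\partial_x^2+\partial_y^2$, the formal limit $\varepsilon\to0$ is $h=f_x$ together with the KP-I equation

$$\beta f_{xxxx}-\Delta f=\tfrac32(f_x^2)_x.\tag{1.2}$$

Set $\ell=\sqrt{12\beta}$, $f(X)=-\frac\ell6q(X/\ell)$ and $u=q_x$. Then

$$q_{xxxx}-12\Delta q+3(q_x^2)_x=0,\tag{1.3}$$
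$$(u_{xx}-12u+3u^2)_{xx}-12u_{yy}=0.\tag{1.4}$$

Let $r=|X|$. A *lump* is a nonzero smooth real solution of (1.4) that is $O(r^{-\alpha})$ for some $\alpha>0$. A function is *symmetric* if it is invariant under $X\mapsto-X$.

### 1.2 Previous results

Solitary waves for $\sigma>1/3$ were first found variationally by Groves and Sun [GS] and by Buffoni, Groves, Sun and Wahlén [BGSW].

Gui, Lai, Liu, Wei and Yang [G1] constructed waves modelled on the classical lump, with errors $O(\varepsilon^3)$ in $\eta$ and $O(\varepsilon^2)$ in $\xi$. They studied stability in [G2]. They left the excited lumps as an open problem, the missing ingredient being nondegeneracy.

Explicit families of excited lumps go back to Pelinovsky and Stepanyants [PS] and to Galkin, Pelinovsky and Stepanyants [GPS]. Liu, Wei and Yang [LWY1] proved that every lump is $2\partial_x^2\log\tau$ for a polynomial $\tau$ of degree $k(k+1)$. They showed that the lump even in $x$ and $y$ is unique when $k(k+1)\le600$, and conjectured this for all $k$. Nondegeneracy is proved for $k=1$ in [LW] and for $k=2$ in [LWY2]. For $k\ge3$ there is only a sketch in [LWY2]; see the accounts in [EG] and [GW].

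The strongest existence result we know is that of Groves and Wahlén [GW], who also allow Beltrami vorticity. It gives the waves with $k=1,2$, with error $o(\varepsilon^2)$ in $\eta$. For $k\ge3$ it is conditional on nondegeneracy.

### 1.3 New results

**Theorem 1.** *For $k\ge1$ and $t\in\mathbb C^k$ there are solutions $q_{k,t}$ of (1.3) such that $u_{k,t}=\partial_xq_{k,t}$ is a lump,*
$$q_{k,t}=2k(k+1)\frac{x}{r^2}+O(r^{-2}),\qquad\int u_{k,t}^2=16\pi k(k+1),$$
*and the following hold.*

*(a) Every lump equals $u_{k,t}$ for exactly one pair $(k,t)$. It is symmetric if and only if $t=0$, and $u_{k,0}$ is even in $x$ and in $y$.*

*(b) The smooth solutions of*
$$(v_{xx}-12v+6u_{k,t}v)_{xx}-12v_{yy}=0\tag{1.5}$$
*that tend to zero at infinity form a space of dimension exactly $2k$. If $t=0$, they all satisfy $v(-X)=-v(X)$.*

Put $f_k=-\frac\ell6q_{k,0}(\cdot/\ell)$ and $Q_k=\partial_xf_k$.

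**Theorem 2.** *Let $\sigma>1/3$ and $k\ge1$. There are $\varepsilon_k,\delta_k>0$ such that, for $0<\varepsilon<\varepsilon_k$, problem (1.1) has a smooth solitary wave of speed $(1+\varepsilon^2)^{-1/2}$, with $\eta$ even in $x_1$ and $x_2$, having the following properties.*

*(a) For every $s$, as $\varepsilon\to0$,*
$$\|h-Q_k\|_{H^s}+\|\nabla_X(f-f_k)\|_{H^s}+\|f-f_k\|_{L^\infty}=O(\varepsilon^2).$$
*Thus $\eta=\varepsilon^2Q_k+O(\varepsilon^4)$ and $\xi=\varepsilon f_k+O(\varepsilon^3)$ uniformly. The displayed bound cannot be improved to $o(\varepsilon^2)$.*

*(b) It is the only solitary wave of this speed with $h$ symmetric and $\|h-Q_k\|_{H^6}\le\delta_k$.*

*(c) We have $\int\eta^2\,dx_1dx_2=\frac{16\pi}3\beta k(k+1)\,\varepsilon+O(\varepsilon^3)$. Hence for every $N$, each speed $c<1$ close enough to $1$ carries at least $N$ geometrically distinct solitary waves.*

*(d) Suppose that solitary waves with $\varepsilon_j\to0$ have symmetric profiles $h_j$ converging in $H^6$ to a nonzero limit. Then, for some $k$ and all large $j$, they are the waves above.*

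Theorem 1(a) proves the conjecture of [LWY1]. Theorem 1(b) supplies, for all $k$, the absence of symmetric kernel elements on which [EG] and [GW, Remark 1.3] depend. Theorem 2 extends the main theorem of [G1] to all $k$ without any hypothesis, and gains one power of $\varepsilon$ in both errors even for $k=1$. We do not claim that $\varepsilon_k$ is uniform in $k$.

Besides standard analysis we use two published results. They are needed only for the exhaustion statements in Theorems 1(a) and 2(d).

* **(E1)** [LWY1, Theorem 1]. Every lump is $2\partial_x^2\log\tau$ for a polynomial $\tau$.
* **(E2)** [BS]. A solution of (1.4) with $u,u_x,\partial_x^{-1}u_y\in L^2$ is $O(r^{-2})$.

Several ideas are borrowed. Section 2 uses Baker–Akhiezer functions in the manner of [DKMM], and the classical fact that squared eigenfunctions solve the linearised equation [GGKM]. Section 4 combines the expansion in $z,\bar z$ of [LWY1] with pole and monodromy arguments from [AMM, DG]. Section 5 follows the fixed-point strategy of [SW, GW]. The proof of nondegeneracy in Section 3 does not use the Bäcklund transformations of [LW, LWY2].

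**Notation.** Let $z=x+iy$ and $\langle X\rangle=(1+r^2)^{1/2}$. The class $S^j$ consists of smooth functions with $|\partial^\alpha g|\lesssim\langle X\rangle^{j-|\alpha|}$ for all $\alpha$. Identities modulo $S^j$ are meant for $r\ge1$. If $\chi\in C_c^\infty$ is radial and equals $1$ near $0$, polar coordinates give

$$\int z^{-j}\Delta(\chi z^j)=-4\pi j,\qquad\int\bar z^{-j}\Delta(\chi z^j)=0\qquad(j\ge1).\tag{1.6}$$

We write $\chi_R=\chi(\cdot/R)$.

## 2. The lumps and their eigenfunctions

### 2.1 Construction

Fix $k\ge1$ and put $n=k(k+1)/2$. Identify $t\in\mathbb C^k$ with the odd polynomial $t(s)=\sum_{j=1}^kt_js^{2j-1}$, and let $\bar t$ have the conjugate coefficients. Put

$$\theta=\lambda x+\tfrac i2\lambda^2y,\qquad\Omega(\lambda)=\lambda^3-3\lambda,$$

and, for $s$ near $0$,

$$\nu(s)=\sqrt{1-s^2/3},\qquad\lambda(s)=\nu(s)+s,\qquad\gamma(s)=\sqrt{\lambda'(s)}.$$

Since $\lambda(s)^2+\lambda(s)\lambda(-s)+\lambda(-s)^2=3$, the function $\Omega(\lambda(s))$ is even.

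Let
$$W=s^{-k}\mathbb C\{s^2\}+s^{k+1}\mathbb C\{s^2\}.$$
These are the germs with a pole of order at most $k$ whose $k$ coefficients at $s^{1-k},s^{3-k},\dots,s^{k-1}$ vanish. The space $W$ is invariant under dilations of $s$, conjugation of coefficients, and multiplication by even holomorphic germs. A product of two elements of $W$ has no residue.

Let $\mathcal W_t$ be the space of holomorphic functions $F$ on $\mathbb C\setminus\{\pm1\}$ such that

$$\gamma(s)e^{t(s)}F(\lambda(s))\in W,\qquad\gamma(s)e^{-\bar t(s)}F(-\lambda(s))\in W.\tag{2.1}$$

Then $\Omega\mathcal W_t\subset\mathcal W_t$. Write $F^*(\lambda)=\overline{F(-\bar\lambda)}$. This involution maps $\mathcal W_t$ to $\mathcal W_{-t}$, and $\theta^*=-\theta$ for real $X$. Since $d\lambda=\gamma^2ds$, the product of an element of $\mathcal W_t$ and an element of $\mathcal W_{-t}$ has no residue at $1$ or $-1$.

**Lemma 2.1.** *If $X\in\mathbb R^2$, $m$ is rational, $m(\infty)=0$ and $e^\theta m\in\mathcal W_t$, then $m=0$.*

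*Proof.* The function $mm^*$ has no residues and is $O(\lambda^{-2})$. Its integral over $i\mathbb R$ therefore vanishes. On that line $mm^*=|m|^2$. ∎

For

$$m=1+\sum_{j=1}^k\left(\frac{a_j^+}{(\lambda-1)^j}+\frac{a_j^-}{(\lambda+1)^j}\right)=1+\frac{m_1}\lambda+\frac{m_2}{\lambda^2}+\cdots,\tag{2.2}$$

the condition $\psi:=e^\theta m\in\mathcal W_t$ is a system of $2k$ linear equations for the $2k$ unknowns $a_j^\pm$. By Lemma 2.1 it has a unique solution, which is smooth in $X\in\mathbb R^2$. Define

$$q=q_{k,t}=-2m_1,\qquad u=q_x.$$

The sum of the residues of $mm^*$ is $m_1-\bar m_1$, so $q$ is real. The maps $F\mapsto F(-\lambda)$ and $F\mapsto\overline{F(\bar\lambda)}$ send $\mathcal W_t$ to $\mathcal W_{-\bar t}$ and $\mathcal W_{\bar t}$ respectively. Uniqueness therefore gives

$$q_{k,t}(-x,y)=-q_{k,-\bar t}(x,y),\qquad q_{k,t}(x,-y)=q_{k,\bar t}(x,y).\tag{2.3}$$

For $t=0$ it also gives $\psi^*(X,\lambda)=\psi(-X,\lambda)$.

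The linearisation of (1.3) is the formally symmetric operator
$$Lw=w_{xxxx}-12\Delta w+6(uw_x)_x.$$

**Lemma 2.2.** *The function $q$ solves (1.3). If $\lambda,\mu\ne\pm1$ and $\Omega(\lambda)=\Omega(\mu)$, then $\Psi=\psi(X,\lambda)\psi^*(X,\mu)$ solves $L\Psi=0$.*

*Proof.* Let a dot denote $-2i\partial_y$. We claim that

$$\dot\psi=\psi_{xx}+u\psi,\qquad\psi_{xxx}+(\tfrac32u-3)\psi_x+\tfrac34(u_x+\dot q)\psi=\Omega\psi.\tag{2.4}$$

In each equation the difference of the two sides lies in $\mathcal W_t$.

The first difference is $e^\theta(\dot m-2\lambda m_x-m_{xx}-um)=e^\theta O(\lambda^{-1})$, so it vanishes by Lemma 2.1. In particular $\dot m_1=2m_{2,x}+m_{1,xx}+um_1$.

The second difference is $e^\theta$ times
$$(3m_{1,x}+\tfrac32u)\lambda+\big(3m_{2,x}+3m_{1,xx}+\tfrac32um_1+\tfrac34(u_x+\dot q)\big)+O(\lambda^{-1}).$$
Both displayed coefficients are zero, so Lemma 2.1 applies again.

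The commutator of the two operators in (2.4) is multiplication by $\frac14(q_{xxxx}-12\Delta q+6uu_x)$. It annihilates $\psi$, which proves (1.3).

Conjugating (2.4) shows that $\psi^*=\psi^*(X,\mu)$ satisfies
$$-\dot\psi^*=\psi^*_{xx}+u\psi^*,\qquad\psi^*_{xxx}+(\tfrac32u-3)\psi^*_x+\tfrac34(u_x-\dot q)\psi^*=-\Omega\psi^*.$$
With $Y=\psi_x\psi^*-\psi\psi_x^*$ we obtain $\dot\Psi=Y_x$ and
$$3\dot Y+\Psi_{xxx}=4(\psi_{xxx}\psi^*+\psi\psi^*_{xxx})+6u_x\Psi=(12-6u)\Psi_x.$$
Differentiating in $x$ gives $L\Psi=0$. ∎

### 2.2 Behaviour at infinity

The Riccati–Bessel function
$$B(\zeta)=e^\zeta b(\zeta),\qquad b(\zeta)=\sum_{j=0}^k\frac{(k+j)!}{j!\,(k-j)!}(-2\zeta)^{-j}=1-\frac n\zeta+\cdots,$$
solves
$$B''=(1+2n\zeta^{-2})B.\tag{2.5}$$
Write $B(\zeta)^2=\sum_{j\ge-2k}e_j\zeta^j$.

**Lemma 2.3.** *We have $B\in W$. Moreover $e_j\ne0$ for $j=-2,-4,\dots,-2k$ and for every positive $j\notin\{2,4,\dots,2k\}$. For $j<0$, the coefficient of $\zeta^j$ in $b(\zeta)b(-\zeta)$ is $(-1)^ke_j$.*

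*Proof.* Equation (2.5) is even, and its exponents $-k$ and $k+1$ differ by an odd integer. So $B=B_-+B_+$, with Frobenius solutions $B_-\in\zeta^{-k}\mathbb C\{\zeta^2\}$ and $B_+\in\zeta^{k+1}\mathbb C\{\zeta^2\}$. Both leading coefficients are nonzero, because $B$ is neither even nor odd. Thus $e_{-2k}\ne0$ and $e_1\ne0$.

Next, $b(\zeta)b(-\zeta)=(-1)^k(B_-^2-B_+^2)$. This proves the last assertion. The left side has no positive powers, so $e_{2k+2}$ is twice the leading coefficient of $B_+^2$ and is nonzero.

Finally, with $V=1+2n\zeta^{-2}$ we have $(B^2)'''=4V(B^2)'+2V'B^2$. That is,
$$(j-1)(j+2k)(j-2k-2)\,e_j=4(j-2)\,e_{j-2}.$$
So $e_{j-2}\ne0$ implies $e_j\ne0$ whenever $j\ne2$. ∎

Expand
$$\psi(X,\lambda(s))\,\psi^*(X,\lambda(-s))=\sum_{j\ge-2k}\Psi_j(X)s^j.$$
By Lemma 2.2, $L\Psi_j=0$. For $t=0$ the product is invariant under $(X,s)\mapsto(-X,-s)$, so

$$\Psi_j(-X)=(-1)^j\Psi_j(X)\qquad(t=0).\tag{2.6}$$

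**Lemma 2.4.** *We have*
$$a_j^\pm\in S^{-j},\qquad q=2n(z^{-1}+\bar z^{-1})+S^{-2},\qquad\Psi_j=e_jz^j+S^{j-1}.$$
*If $\tilde t(s)-t(s)=\delta s^d+O(s^{d+2})$ with $d\in\{1,3,\dots,2k-1\}$, then*
$$q_{k,\tilde t}-q_{k,t}=2(-1)^ke_{-d-1}\big(\delta z^{-d-1}+\bar\delta\bar z^{-d-1}\big)+O(r^{-d-2}).\tag{2.7}$$

*Proof.* The odd parts in $s$ of $\theta(\lambda(s))$ and $\theta(-\lambda(s))$ are $s(x+iy\nu)$ and $-s(x-iy\nu)$. The even parts can be dropped from (2.1).

Put $\rho=1/r$, $\omega=z/r$, $s=\rho\zeta$ and $a_j^\pm=\rho^jA_j^\pm$. The linear system for $A_j^\pm$ has coefficients that are smooth in $(\rho,\omega)$ up to $\rho=0$. At $\rho=0$ it reads
$$e^{\omega\zeta}\Big(1+\sum A_j^+\zeta^{-j}\Big)\in W,\qquad e^{-\bar\omega\zeta}\Big(1+\sum A_j^-(-\zeta)^{-j}\Big)\in W.$$

This system is invertible. Indeed, suppose $e^\zeta\zeta^{-k}P(\zeta)\in W$ for a polynomial $P$ of degree less than $k$. The odd part of $e^\zeta P$ is $O(\zeta^{2k+1})$ and is annihilated by $(\partial_\zeta^2-1)^k$. It therefore vanishes, and so $P=0$.

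Hence the $A_j^\pm$ are smooth up to $\rho=0$. Since $B\in W$, at $\rho=0$ we have
$$m(X,\lambda(\rho\zeta))=b(\omega\zeta),\qquad m(X,-\lambda(\rho\zeta))=b(-\bar\omega\zeta).$$
The corresponding values of $m^*$ are $b(-\omega\zeta)$ and $b(\bar\omega\zeta)$. The product defining the $\Psi_j$ thus equals $B(\omega\zeta)^2$ at $\rho=0$. A function $r^jF(1/r,\omega)$ with $F$ smooth belongs to $S^j$ for large $r$. This proves the first three claims.

For (2.7), let $\tilde m$ correspond to $\tilde t$. The sum of the residues of $\tilde mm^*$ is $-\frac12(q_{k,\tilde t}-q_{k,t})$. By (2.1), the residue at $1$ equals
$$\operatorname{Res}_{s=0}\,(1-e^{\tilde t(s)-t(s)})\gamma^2\,(\tilde mm^*)(\lambda(s))=-\delta\rho^{d+1}\operatorname{Res}_{\zeta=0}\zeta^db(\omega\zeta)b(-\omega\zeta)+O(\rho^{d+2}).$$
By Lemma 2.3 the main term is $-(-1)^ke_{-d-1}\delta z^{-d-1}$. The same calculation at $-1$ gives its complex conjugate. ∎

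In particular $u\in S^{-2}$ is a lump. Multiply (1.3) by $x\chi_R$, integrate by parts and let $R\to\infty$. By (1.6) this gives $3\int u^2=96\pi n$, which is the integral formula in Theorem 1.

## 3. Nondegeneracy: proof of Theorem 1(b)

We first show that a kernel element has a multipole expansion. The growing solutions $\Psi_j$ then exclude all but $2k$ leading multipoles. Finally we show that a kernel element with no multipoles vanishes.

**Lemma 3.1.** *Let $E$ be smooth away from $0$, with $|\partial^\alpha E|\lesssim r^{-1-|\alpha|}$. Let $N\ge0$, and let $g\in L^1$ be smooth with $|\partial^\alpha g|\lesssim\langle X\rangle^{-2-\min(N,|\alpha|)}$ for all $\alpha$. Then*
$$|\partial^\alpha(E*g)|\lesssim\langle X\rangle^{-1-\min(N,|\alpha|)}.$$

*Proof.* For $r\le1$, put the derivatives on $g$. For $r\ge1$, split $g(X')$ with a smooth cutoff that equals $1$ on $|X'|\le r/4$ and $0$ on $|X'|\ge r/2$.

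On the inner part put the derivatives on $E$. This gives $O(r^{-1-|\alpha|})$. On the outer part put them on $g$. With $j=\min(N,|\alpha|)$, this gives at most
$$C\int_{|X'|\ge r/4}|X-X'|^{-1}|X'|^{-2-j}\,dX'\lesssim r^{-1-j}.\qquad∎$$

Let $v$ be a smooth solution of (1.5) tending to zero at infinity.

**Step 1: $v=w_x$ with $w\in S^{-1}$ and $Lw=0$.** Put $g=6uv\in L^2$ and $P_0(p)=p_1^4+12|p|^2$. Then $P_0\hat v=p_1^2\hat g$. So $v-\mathcal F^{-1}(p_1^2\hat g/P_0)$ is a polynomial. It lies in $C_0+L^2$, hence is zero. Since $p_1^2/P_0\lesssim\langle p\rangle^{-1}$, iteration gives $v\in H^\infty$. Also $g\in L^1$, because $u,v\in L^2$.

Define $\hat w=-ip_1\hat g/P_0$. Then $w_x=v$ and $Lw=0$. Using a cutoff near $p=0$, write
$$-ip_1/P_0=\hat E_0+\langle p\rangle^4\hat E_1.$$
Here $\hat E_0$ is compactly supported and $|\partial^\alpha\hat E_0|\lesssim|p|^{-1-|\alpha|}$, so $E_0\in S^{-1}$ by dyadic decomposition. All derivatives of $\hat E_1$ are integrable, so $E_1$ is bounded and rapidly decreasing.

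Thus $w=E_0*g+E_1*(1-\Delta)^2g$ satisfies the conclusion of Lemma 3.1 whenever $g$ satisfies its hypothesis. The hypothesis holds for $N=0$. Since $g=6uw_x$ and $u\in S^{-2}$, the conclusion for $N$ implies the hypothesis for $N+1$. Hence $w\in S^{-1}$.

**Step 2: the leading multipole.** Suppose $Lw=0$ and $w\in S^{-j}$ with $j\ge1$. Then
$$48w_{z\bar z}=w_{xxxx}+6(uw_x)_x\in S^{-j-4}.$$
So $Y=z^{j+1}w_z$ is bounded and $Y_{\bar z}\in S^{-3}$. By Lemma 3.1, $(\pi z)^{-1}*Y_{\bar z}\in S^{-1}$. By Liouville's theorem, $Y$ differs from this function by a constant. The same argument applies to $\bar z^{j+1}w_{\bar z}$. Integrating from infinity, we obtain constants $a,a'$ with

$$w=az^{-j}+a'\bar z^{-j}+S^{-j-1}.\tag{3.1}$$

**Step 3: only $j=2,4,\dots,2k$ occur.** The function $L(\chi_R\Psi_j)$ is supported where $r\asymp R$. By Lemma 2.4 it equals $-12e_j\Delta(\chi_Rz^j)+O(R^{j-3})$ there. Hence, by (1.6) and (3.1),
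$$0=\int w\,L(\chi_R\Psi_j)=48\pi je_ja+O(R^{-1}).$$
So $e_ja=0$. Using $\overline{\Psi_j}$ gives $e_ja'=0$.

If $j\notin\{2,4,\dots,2k\}$, Lemma 2.3 yields $w\in S^{-j-1}$. If $j\in\{2,4,\dots,2k\}$, then $e_{-j}\ne0$, and subtracting multiples of $\Psi_{-j}$ and $\overline{\Psi_{-j}}$ puts $w$ in $S^{-j-1}$. By induction, $w$ is a linear combination of

$$\Psi_{-2},\ \overline{\Psi_{-2}},\ \dots,\ \Psi_{-2k},\ \overline{\Psi_{-2k}}\tag{3.2}$$

plus a Schwartz function annihilated by $L$.

**Step 4: a Schwartz solution of $Lw=0$ vanishes.** In this step, hats and norms refer to the variable $x$ only. For real $p\ne0$ put
$$\nu=\sqrt{1+p^2/12},\qquad\varpi=p\nu,\qquad\lambda=\pm\nu-\tfrac i2p,\qquad\mu=\pm\nu+\tfrac i2p.$$
Then $\Omega(\lambda)=\Omega(\mu)$, and both points are at distance at least $|p|/2$ from $1$ and $-1$. By (2.2) and Lemmas 2.2 and 2.4, $L$ annihilates
$$\Psi=e^{-ipx\pm\varpi y}\Big(1+\sum_lg_l(X)h_l^\pm(p)\Big).$$
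The sum is finite, with $g_l\in S^{-j_l}$, $|h_l^\pm(p)|\lesssim|p|^{-j_l}$ and $j_l\ge1$.

The integral $\int(w_y\Psi-w\Psi_y)\,dx$ is independent of $y$. Letting $y$ tend to infinity in the direction in which $\Psi$ decays, we see that it is zero. Therefore

$$\hat w_y\mp\varpi\hat w=-\sum_lh_l^\pm(p)\Big[(g_lw_y-w\,\partial_yg_l)^\wedge\mp\varpi\,(g_lw)^\wedge\Big].\tag{3.3}$$

Put
$$M(y)^2=\|w_y\|_2^2+\|w_x\|_2^2+\tfrac1{12}\|w_{xx}\|_2^2+\langle y\rangle^{-2}\|w\|_2^2.$$
The $l$-th bracket in (3.3) has $L^2$ norm $O(\langle y\rangle^{-j_l}M)$. For $|p|\ge\langle y\rangle^{-1}$ we have $|ph_l^\pm|\lesssim\langle y\rangle^{j_l-1}$. Thus $p(\hat w_y\mp\varpi\hat w)$ has $L^2$ norm $O(M/\langle y\rangle)$ on this set. On the complementary set the same bound is immediate. Using both signs,

$$\|w_{xy}\|_2+\|w_{xx}\|_2+\|w_{xxx}\|_2\lesssim M/\langle y\rangle.\tag{3.4}$$

The equation reads $w_{yy}=(\frac1{12}w_{xxx}-w_x+\frac12uw_x)_x$. Integration by parts and (3.4) give
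$$\tfrac12(M^2)'=\operatorname{Re}\int\overline{w_{xy}}\,\big(2w_x-\tfrac16w_{xxx}-\tfrac12uw_x\big)dx+O\Big(\frac{M^2}{\langle y\rangle}\Big)=O\Big(\frac{M^2}{\langle y\rangle}\Big).$$
By Gronwall's inequality, either $M\equiv0$ or $M(y)\gtrsim\langle y\rangle^{-C}$. Since $w$ is a Schwartz function, $M\equiv0$.

So $v$ lies in the span of the $x$-derivatives of (3.2). These derivatives solve (1.5), and by Lemma 2.4 they decay and are linearly independent. For $t=0$ they are odd, by (2.6). This proves Theorem 1(b). ∎

## 4. Classification: proof of Theorem 1(a)

Let $u=2\partial_x^2\log\tau$ be a lump, as in (E1). Remove from $\tau$ all factors depending only on $y$. Then $u$ determines $\tau$ up to a constant, so we may take $\tau$ real. In Hirota's notation put
$$\mathcal B=D_x^4-12(D_x^2+D_y^2)=(D_z+D_{\bar z})^4-48D_zD_{\bar z}.$$
Then
$$\tau^{-2}\,\mathcal B\,\tau\cdot\tau=u_{xx}+3u^2-12u-24(\log\tau)_{yy}.$$

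By (1.4) this function is affine in $x$. Letting $x\to\infty$ shows that it equals $-24(\log A)''$, where $A(y)$ is the leading coefficient of $\tau$ in $x$. A complex zero $y_0$ of $A$ would force $y-y_0$ to divide $\tau$. So $A$ is constant and $\mathcal B\,\tau\cdot\tau=0$.

The top homogeneous part of $\tau$ therefore satisfies $\partial_z\partial_{\bar z}\log\tau_{\rm top}=0$. Factoring it into linear forms shows that it is a monomial in $z,\bar z$. As it is real, we may normalise $\tau_{\rm top}=(z\bar z)^n$, with $n\ge1$.

**Lemma 4.1.** *We have $n=k(k+1)/2$ for some $k\ge1$. If $\tilde\tau\ne\tau$ is another normalised real solution with the same $n$, then the top homogeneous part of $\tilde\tau-\tau$ is*
$$(z\bar z)^n(az^{-d}+\bar a\bar z^{-d}),\qquad a\ne0,\quad d\in\{1,3,\dots,2k-1\}.$$

*Proof.* **Reduction to KdV.** Give $z^{n-i}\bar z^{n-j}$ the *index* $\alpha=(i,j)$, the *depth* $i+j$ and the *weight* $i+3j$. For polynomials $F,T$, the coefficient of $z^{2n-I-1}\bar z^{2n-J-1}$ in $\mathcal B\,F\cdot T$ has the form

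$$-48\sum_{\alpha+\alpha'=(I,J)}(i-i')(j-j')F_\alpha T_{\alpha'}+\sum_{\alpha+\alpha'+\mu=(I,J)}C_{\alpha\alpha'\mu}F_\alpha T_{\alpha'}.\tag{4.1}$$

Here $\mu$ ranges over $(3,-1),(2,0),(1,1),(0,2),(-1,3)$. These all have depth $2$ and nonnegative weight. Only $(3,-1)$, which comes from $D_z^4$, has weight zero.

Take $F=T=\tau$ and $I+J>0$. If $IJ=0$, the weight of $(I,J)$ is at least its depth. If $IJ\ne0$, then (4.1) expresses $96IJ\,\tau_{(I,J)}$ through coefficients of smaller depth. By induction on depth, all monomials of $\tau$ have nonnegative weight, and the part of weight zero depends only on $n$. That part is $\bar z^n\Theta$, for a polynomial
$$\Theta=z^n+\sum_{l\ge1}c_l\bar z^lz^{n-3l}.$$

Now take $F=\tilde\tau-\tau$ and $T=\frac12(\tilde\tau+\tau)$, so that $\mathcal B\,F\cdot T=0$. Let $d\ge1$ be the least depth occurring in $F$. By (4.1), only the indices $(d,0)$ and $(0,d)$ occur at that depth. By reality their coefficients are $a$ and $\bar a$, with $a\ne0$. The same induction shows that all monomials of $F$ have weight at least $d$. The part of weight $d$ is $\bar z^ng$, for a polynomial
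$$g=az^{n-d}+\sum_{l\ge1}a_l\bar z^lz^{n-d-3l}.$$

Take the terms of least weight in the two bilinear equations and cancel $\bar z^{2n}$. This gives

$$(D_z^4-48D_zD_{\bar z})\,\Theta\cdot\Theta=0,\qquad(D_z^4-48D_zD_{\bar z})\,g\cdot\Theta=0.\tag{4.2}$$

For the first assertion of the lemma alone, take $g=0$.

**Local analysis.** Regard $\bar z$ as an independent variable, near a generic value. By (4.2), $v^\delta=2\partial_z^2\log(\Theta+\delta g)$ satisfies

$$v^\delta_{zzz}+6v^\delta v^\delta_z-48v^\delta_{\bar z}=O(\delta^2)\tag{4.3}$$

away from the zeros of $\Theta$. Write $v=v^0$ and $\tilde v=\partial_\delta v^\delta|_{\delta=0}=2\partial_z^2(g/\Theta)$.

Let $z_0$ be a root of $\Theta$ of multiplicity $j$. At $\delta=0$, the coefficient of $(z-z_0)^{-5}$ in (4.3) is $48(j-j^2)$. So $j=1$, and near $z_0$ we can write
$$v^\delta=-2(z-z_\delta)^{-2}+H_\delta(z)$$
with $H_\delta$ holomorphic. The coefficient of $(z-z_\delta)^{-2}$ in (4.3) is $12H_\delta'(z_\delta)$, which must be $O(\delta^2)$. Hence $H_0'(z_0)=0$. Moreover, with $z_1=\partial_\delta z_\delta|_{\delta=0}$,

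$$\tilde v=-z_1v_z+\tilde H,\qquad\tilde H\text{ holomorphic},\qquad\tilde H'(z_0)=0.\tag{4.4}$$

Consider the equation $\varphi''+v\varphi=E\varphi$. For $\varphi=\sum_{j\ge0}\alpha_j(z-z_0)^{j-1}$, the Frobenius recursion is
$$j(j-3)\alpha_j=(E-H_0(z_0))\alpha_{j-2}-H_0'(z_0)\alpha_{j-3}-\cdots.$$
It gives $\alpha_1=0$, and there is no obstruction at $j=3$. So every solution is meromorphic in $\mathbb C$, and $\varphi^2$ has at most double poles, without residues.

Also $v_z\varphi^2=(\varphi'^2+(v-E)\varphi^2)'$. By (4.4), $\tilde v\varphi^2$ therefore has no residues. Thus, for large $R$,

$$\oint_{|z|=R}\tilde v\varphi^2\,dz=0.\tag{4.5}$$

**Rescaling.** Put $z=R\zeta$ and $E=R^{-2}$, and let $R\to\infty$. Uniformly on $|\zeta|=1$,
$$R^2v\to-2n\zeta^{-2},\qquad R^{d+2}\tilde v\to2ad(d+1)\zeta^{-d-2}.$$
Solutions with fixed Cauchy data at $\zeta=1$ converge along the circle to solutions of (2.5). So (2.5) has trivial monodromy. Its exponents $\frac12\pm\sqrt{\frac14+2n}$ are then integers, which means $2n=k(k+1)$.

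Choosing the Cauchy data of $B$ and passing to the limit in (4.5) gives $e_{d+1}=0$. By Lemma 2.3, $d+1\in\{2,4,\dots,2k\}$. ∎

Now let $\tilde u$ be any lump. Let $\tilde\tau$ be its normalised polynomial, put $\tilde q=2\partial_x\log\tilde\tau$, and take $k$ from Lemma 4.1. By Lemma 2.4, the polynomial of each $u_{k,t}$ has the same $n$. If $\tilde u\ne u_{k,t}$, Lemma 4.1 gives
$$\tilde q-q_{k,t}=-2d\,(az^{-d-1}+\bar a\bar z^{-d-1})+O(r^{-d-2}),$$
with $a\ne0$ and $d\in\{1,3,\dots,2k-1\}$.

By (2.7), we can cancel the leading term by changing the coefficient of $s^d$ in $t$. This either gives $\tilde u=u_{k,t}$ or increases $d$. After at most $k$ steps, $\tilde u=u_{k,t}$.

Formula (2.7) also shows that $t\mapsto u_{k,t}$ is injective, and $\int u^2$ determines $k$. Finally, (2.3) gives $u_{k,t}(-X)=u_{k,-t}(X)$ and the evenness of $u_{k,0}$. This proves Theorem 1(a). ∎

## 5. Water waves: proof of Theorem 2

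Fix $k$ and write $Q=Q_k$. Constants may depend on $k$, $\sigma$ and the Sobolev index, but not on $\varepsilon$.

### 5.1 Reformulation

We regard all functions as functions of $X$. The physical gradient is $\nabla=(\nabla_1,\nabla_2)=(\varepsilon\partial_x,\varepsilon^2\partial_y)$. Its symbol is $i\kappa$, where $\kappa=(\varepsilon p_1,\varepsilon^2p_2)$. Put $a=|\kappa|$.

For $-1<Z<0$ set
$$\varepsilon^2\phi=\Phi|_{x_3=Z+(1+Z)\eta},\qquad U=(U',U_3)=(\nabla\phi,\phi_Z).$$
Then $f=\varepsilon\phi|_{Z=0}$, and $\nabla\phi|_{Z=0}$ equals
$$V:=\int_{-1}^0\big(U'+(1+Z)\nabla U_3\big)dZ.$$

Change variables in the weak form of the first three equations of (1.1). In the fourth, eliminate $\Phi_{x_3}$ using the third. The system becomes

$$\iint(U-\varepsilon^2F)\cdot(\nabla\chi,\chi_Z)+c\int(\nabla_1h)\,\chi|_{Z=0}=0\quad\text{for all }\chi\in C_c^\infty(\mathbb R^2\times[-1,0]),\tag{5.1}$$
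$$h-\sigma\nabla\!\cdot\!\nabla h-cV_1=\varepsilon^2F_0.\tag{5.2}$$

Here $F=(F',F_3)$ and

$$
\begin{aligned}
F'&=-hU'+(1+Z)U_3\nabla h,\\
F_3&=(1+Z)\nabla h\cdot U'+\frac{h-\varepsilon^2(1+Z)^2|\nabla h|^2}{1+\varepsilon^2h}\,U_3,\\
F_0&=-\frac{|V|^2}2+\frac{(\varepsilon^2\nabla h\cdot V-c\nabla_1h)^2}{2(1+\varepsilon^4|\nabla h|^2)}+\frac\sigma{\varepsilon^2}\nabla\!\cdot\!\Big(\frac{\nabla h}{\sqrt{1+\varepsilon^4|\nabla h|^2}}-\nabla h\Big).
\end{aligned}\tag{5.3}
$$

Fix an integer $s\ge4$. For $j=0,1,2$ let $A^j$ have the norm $\sum_{|\alpha|\le j}\|\nabla^\alpha\cdot\|_{H^s}$. These spaces are Banach algebras, uniformly in $\varepsilon$. Let
$$\mathcal X=A^2\times(L^2_ZA^1)^3,\qquad\mathcal Y=A^0\times(L_Z^2A^1)^3.$$
We restrict both spaces to real elements whose last component is odd under $X\mapsto-X$ and whose other components are even.

Formula (5.3) defines a map $\mathcal N(h,U)=(F_0,F)$ from any fixed ball of $\mathcal X$ into $\mathcal Y$, for small $\varepsilon$. By the algebra property, $\mathcal N$ and its first two derivatives are bounded uniformly in $\varepsilon$.

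### 5.2 The linear problem

Put
$$P=\beta p_1^4+|p|^2,\qquad K=p_1^2/P\lesssim\langle p\rangle^{-1},\qquad K_\varepsilon=K\mathbf 1_{\{a\le1\}}.$$
We use the same letters for the corresponding Fourier multipliers. Equation (1.2) gives

$$Q=-\tfrac32K(Q^2),\qquad\hat f_k=\tfrac32\,ip_1\widehat{Q^2}/P.\tag{5.4}$$

For $\mathbf F=(F_0,F)\in\mathcal Y$ write $T=T\mathbf F=F_0+\int F_1\,dZ$ and $F_\perp=(F_2,F_3)$. Define $U_\perp$ likewise.

**Lemma 5.1.** *For given $\mathbf F\in\mathcal Y$, equations (5.1)–(5.2) have a unique solution $(h,U)=\mathcal M\mathbf F\in\mathcal X$ with $U$ a gradient. It satisfies*
$$\|h-K_\varepsilon T\|_{A^2}+\|U_1-K_\varepsilon T\|_{L^2A^1}\lesssim\varepsilon^2\|\mathbf F\|_{\mathcal Y}+\varepsilon\|F_\perp\|_{L^2A^1},\qquad\|U_\perp\|_{L^2A^1}\lesssim\varepsilon\|\mathbf F\|_{\mathcal Y}.$$

*Proof.* We work at a fixed frequency $p\ne0$, and $\|\cdot\|$ denotes the $L^2_Z$ norm. Put
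$$C(Z)=\frac{\cosh a(1+Z)}{\cosh a},\qquad\mathbf C=(i\kappa C,C'),\qquad g=\|\mathbf C\|^2=a\tanh a,\qquad G=\int\hat F\cdot\overline{\mathbf C}\,dZ.$$
Let $\Pi$ be the orthogonal projection onto $\{(i\kappa\chi,\chi'):\chi\in H^1,\ \chi(0)=0\}$. This space is orthogonal to $\mathbf C$.

Write $\zeta=\hat\phi|_{Z=0}$. Testing (5.1) against this space and against $\mathbf C$ shows that the system is equivalent to
$$\hat U=\zeta\mathbf C+\varepsilon^2\Pi\hat F,\qquad g\zeta+ic\kappa_1\hat h=\varepsilon^2G,\qquad(1+\sigma a^2)\hat h-ic\kappa_1\zeta=\varepsilon^2\hat F_0.$$
With $D=g(1+\sigma a^2)-c^2\kappa_1^2$, the solution is

$$\zeta=\frac{\varepsilon^2}D\big((1+\sigma a^2)G-ic\kappa_1\hat F_0\big),\qquad\hat h=\frac{\varepsilon^2}D\big(g\hat F_0+ic\kappa_1G\big).\tag{5.5}$$

The inequality $\tanh a\ge a/(1+a^2/3)$ gives

$$D\ge(1-c^2)\kappa_1^2+\kappa_2^2+\frac{\beta a^4}{1+a^2/3}>0.\tag{5.6}$$

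*The range $a>1$.* Here $D\gtrsim a^3$ and $|G|\le a^{1/2}\|\hat F\|$. Hence

$$a^2|\hat h|+a\|\hat U\|+|\zeta|\lesssim\varepsilon^2\big(|\hat F_0|+a\|\hat F\|\big).\tag{5.7}$$

*The range $a\le1$.* By (5.6),
$$\varepsilon|\kappa_1|+|\kappa_2|+a^2\lesssim D^{1/2}.$$
We have $D=(1-c^2)\kappa_1^2+\kappa_2^2+\beta a^4+O(a^6)$ and $\varepsilon^4P=\varepsilon^2\kappa_1^2+\kappa_2^2+\beta\kappa_1^4$. Therefore $|D-\varepsilon^4P|\lesssim(\varepsilon^2+a^2)\varepsilon^4P$, and so

$$\Big|\frac1D-\frac1{\varepsilon^4P}\Big|\lesssim\frac{\varepsilon^2+a^2}D,\qquad\Big|\frac{\varepsilon^2\kappa_1^2}D-K\Big|\lesssim\varepsilon^2.\tag{5.8}$$

Put $\mathfrak f=|\hat F_0|+\|\hat F\|$ and $\mathfrak f_\perp=\|\hat F_\perp\|$. We have $C=1+O(a^2)$, $C'=O(a^2)$ and $g=\kappa_1^2+O(D)$. Thus (5.5) becomes

$$
\begin{aligned}
\zeta&=\frac{\varepsilon^2}D\Big(-i\kappa_1\hat T+O\big((\varepsilon^2+a^2)|\kappa_1|\mathfrak f+D^{1/2}\mathfrak f_\perp\big)\Big),\\
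\hat h&=\frac{\varepsilon^2}D\Big(\kappa_1^2\hat T+O\big(D\mathfrak f+|\kappa_1|D^{1/2}\mathfrak f_\perp\big)\Big).
\end{aligned}\tag{5.9}
$$

By (5.8), both $\hat h$ and $\hat U_1$ equal $K\hat T+O(\varepsilon^2\mathfrak f+\varepsilon\mathfrak f_\perp)$. Also
$$\|\hat U_\perp\|\lesssim D^{1/2}|\zeta|+\varepsilon^2\mathfrak f\lesssim\varepsilon\mathfrak f.$$
Together with (5.7) and Plancherel's theorem, this proves the lemma. ∎

Since $\hat f=\varepsilon\zeta$ and $D^{1/2}\gtrsim\varepsilon^2|p|$, formulas (5.8) and (5.9) also give

$$|p|\,\big|\hat f+ip_1\hat T/P\big|\lesssim\varepsilon^2\langle p\rangle\mathfrak f+\varepsilon\mathfrak f_\perp\qquad(a\le1).\tag{5.10}$$

### 5.3 Existence

We solve $\mathbf w=\mathcal M\mathcal N(\mathbf w)$ for $\mathbf w=(h,U)\in\mathcal X$. Write $\iota v=(v,(v,0,0))$ and $\mathbf w_0=\iota Q$. Scalar Sobolev spaces are now restricted to symmetric functions.

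Lemma 5.1 says that $\mathcal M=\iota K_\varepsilon T+O(\varepsilon)$ as an operator from $\mathcal Y$ to $\mathcal X$. The operator $\iota K_\varepsilon:H^{s-1}\to\mathcal X$ is uniformly bounded.

Since $\nabla Q=O(\varepsilon)$ in every Sobolev space,

$$\mathcal N(\mathbf w_0)=\big(-\tfrac12Q^2,(-Q^2,0,0)\big)+O(\varepsilon)\quad\text{in }\mathcal Y.\tag{5.11}$$

By (5.4), $\mathbf w_0-\mathcal M\mathcal N(\mathbf w_0)=O(\varepsilon)$ in $\mathcal X$.

Differentiate (5.3), using that $\nabla:H^s\to H^{s-1}$ has norm $O(\varepsilon)$. This gives $T\,d\mathcal N(\mathbf w_0)=J+O(\varepsilon)$ as an operator from $\mathcal X$ to $H^{s-1}$, where
$$J(h,U)=-Q\Big(h+2\int U_1\,dZ\Big).$$
Hence $\mathcal M\,d\mathcal N(\mathbf w_0)=\iota K_\varepsilon J+O(\varepsilon)$ on $\mathcal X$.

The operator $QK$ is compact on $H^s$, since $K$ gains a derivative and $Q\in S^{-2}$. Suppose $(I+3QK)v_0=0$. Then $v=Kv_0$ is symmetric and satisfies $v=-3K(Qv)$. After rescaling, this is (1.5) with $t=0$. Theorem 1(b) gives $v=0$, and so $v_0=0$. Thus $I+3QK$ is invertible.

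Since $\sup|K-K_\varepsilon|\lesssim\varepsilon$, the operator $I-J\iota K_\varepsilon=I+3QK_\varepsilon$ is uniformly invertible on $H^s$. The identity $(I-AB)^{-1}=I+A(I-BA)^{-1}B$ then shows that $I-\iota K_\varepsilon J$ is uniformly invertible on $\mathcal X$, and that $I+3K_\varepsilon Q$ is uniformly invertible on $H^s$.

Consequently
$$\mathbf w\mapsto\mathbf w-\big(I-\mathcal M\,d\mathcal N(\mathbf w_0)\big)^{-1}\big(\mathbf w-\mathcal M\mathcal N(\mathbf w)\big)$$
is a contraction of a ball about $\mathbf w_0$ whose radius is independent of $\varepsilon$. Its unique fixed point satisfies

$$\|\mathbf w-\mathbf w_0\|_{\mathcal X}\lesssim\varepsilon.\tag{5.12}$$

By uniqueness, the solutions for different $s$ coincide for small $\varepsilon$. The reflection $y\mapsto-y$ preserves the problem and fixes $\mathbf w_0$, so $h$ is even in both variables.

We have $\eta\in H^6\subset C^{4,1/2}$, and $\Phi$ is a finite-energy weak solution of the Neumann problem in (1.1). By local Schauder theory it is classical, and (5.2) gives the last equation of (1.1). Alternating Schauder estimates for the Neumann problem and for the mean curvature equation shows that the wave is smooth.

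### 5.4 Proof of (a) and (c)

By (5.11) and (5.12), $F_\perp=O(\varepsilon)$ at the solution. Lemma 5.1 now gives
$$h=K_\varepsilon T+O(\varepsilon^2),\qquad U_1=h+O(\varepsilon^2),\qquad U_\perp=O(\varepsilon).$$
In $H^{s-1}$ it follows that $V_1=h+O(\varepsilon^2)$, $V_2=O(\varepsilon)$ and $\nabla h=O(\varepsilon)$. By (5.3),
$$F_0=-\tfrac12h^2+O(\varepsilon^2),\qquad T=-\tfrac32h^2+O(\varepsilon^2)\qquad\text{in }H^{s-1}.$$
Since $Q\in H^\infty$, (5.4) gives $Q=-\frac32K_\varepsilon(Q^2)+O(\varepsilon^2)$. Subtracting,
$$(I+3K_\varepsilon Q)(h-Q)=-\tfrac32K_\varepsilon\big((h-Q)^2\big)+O(\varepsilon^2)=O(\varepsilon^2)\quad\text{in }H^s.$$
Hence $\|h-Q\|_{H^s}\lesssim\varepsilon^2$, and $T+\frac32Q^2=O(\varepsilon^2)$ in $H^{s-1}$. Now (5.4), (5.7) and (5.10) give
$$\|\nabla_X(f-f_k)\|_{H^{s-1}}\lesssim\varepsilon^2.$$

Each term of (5.3) is a product of two $L^2$ factors and a bounded factor. Therefore the bounds
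$$\mathbf F=O(1),\qquad F_\perp=O(\varepsilon),\qquad T+\tfrac32Q^2=O(\varepsilon^2)$$
also hold in $L^1_X$, with $L^2$ in $Z$. So they hold uniformly in $p$ for the Fourier transforms. By (5.10), $|\hat f-\hat f_k|\lesssim\varepsilon^2/|p|$ for $|p|\le1$. Together with the gradient bound, this gives $\|\hat f-\hat f_k\|_{L^1}\lesssim\varepsilon^2$. This proves the $L^\infty$ estimate, for the potential normalised to vanish at infinity.

For optimality, note that $V_1=f_x$. Equation (5.2) therefore gives
$$\varepsilon^{-2}(h-f_x)\to\sigma Q_{xx}-\tfrac12Q-\tfrac12Q^2\quad\text{in }L^2.$$
The limit is nonzero: along the $x$-axis $Q$ has exact order $r^{-2}$, while the other terms are $O(r^{-4})$. So $h-Q$ and $f_x-Q$ cannot both be $o(\varepsilon^2)$. This proves (a).

Part (c) follows from $\int\eta^2\,dx_1dx_2=\varepsilon\int h^2\,dX$ and $\int Q_k^2=\frac\beta3\int u_{k,0}^2$.

### 5.5 Proof of (b) and (d)

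Take $s=4$. Consider any solitary wave with $h$ symmetric and in a fixed ball of $H^6$. Let $\Pi_1$ be the orthogonal projection onto $\{(i\kappa\chi,\chi'):\chi\in H^1(-1,0)\}$. Then (5.1) says
$$\hat U=c\,\mathcal H\hat h+\varepsilon^2\Pi_1\hat F,\qquad\mathcal H=-i\kappa_1\mathbf C/g.$$

For fixed $h$, the map $U\mapsto F$ is linear and uniformly bounded, both on $L^2$ and on $L^2_ZA^1$. Also $\|\mathcal H\|_{L^2_Z}\lesssim\langle a\rangle$. For small $\varepsilon$, a Neumann series shows that $\mathbf w=(h,U)$ belongs to a fixed ball of $\mathcal X$, with $U=\mathcal Hh+O(\varepsilon^2)$. By Lemma 5.1, $\mathbf w=\mathcal M\mathcal N(\mathbf w)$.

For $p_1\ne0$ we have $\mathcal H\to(1,0,0)$ as $\varepsilon\to0$. Dominated convergence gives
$$\|\mathbf w-\mathbf w_0\|_{\mathcal X}\lesssim\|h-Q\|_{H^6}+o(1).$$
For small $\delta_k$ and $\varepsilon_k$, this places $\mathbf w$ in the uniqueness ball of Section 5.3. This proves (b).

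In the situation of (d), Lemma 5.1 gives $h_j=K_{\varepsilon_j}T+O(\varepsilon_j)$, $U_1=h_j+O(\varepsilon_j)$ and $U_\perp=O(\varepsilon_j)$. By (5.3), $T=-\frac32h_j^2+O(\varepsilon_j)$ in $H^3$. The limit therefore satisfies
$$h_\infty=-\tfrac32K(h_\infty^2).$$
This implies $h_\infty\in H^\infty$ and $\partial_x^{-1}\partial_yh_\infty\in L^2$. By (E2), $-6h_\infty(\ell\,\cdot)$ is a symmetric lump. Theorem 1(a) gives $h_\infty=Q_k$ for some $k$, and (b) completes the proof. ∎
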